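\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{enumitem}

\title[Relation ranges of linear groups]{Relation ranges of linear groups and of subgroups of hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{que}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\N}{\mathbf{N}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}

\begin{document}

\begin{abstract}
The relation range of a finitely generated group records the scales at which new relations appear. We determine the relation ranges of finitely generated linear groups: up to multiplicative equivalence, they are exactly the complements of recursively enumerable sets. All of them occur in a single group $\SL_d(\Z)$. The same classification holds for subgroups of right-angled Artin groups, for subgroups of products of two hyperbolic groups, and for automaton groups. This answers a question of Cornulier and Le Boudec and disproves a conjecture of Bartholdi.

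We also give an explicit hyperbolic small cancellation group containing a finitely generated subgroup that is lacunary hyperbolic but not hyperbolic. This subgroup is linear over $\Z$, which answers a question of Olshanskii, Osin and Sapir.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a group with a finite generating subset $S$, and let $N$ be the kernel of $F_S\twoheadrightarrow G$. Elements of $N$ are called \textbf{relations}. Write $N_n$ for the normal closure in $F_S$ of the relations of length at most $n$. The \textbf{relation range} of $(G,S)$ is
\[\RR_S(G)=\{n\ge 1: N_n\neq N_{n-1}\}.\]
Two subsets of $\N=\{0,1,\dots\}$ are \textbf{equivalent}, written $\sim$, if there is $c\ge 1$ such that whenever one of them contains an element $a>c$, the other one meets $[a/c,ca]$. Bowditch \cite{Bow} proved that the class $\RR(G)$ of $\RR_S(G)$ is a quasi-isometry invariant; see also \cite[Cor.\ 3.4]{CLB}. It is the class of finite sets if and only if $G$ is finitely presented. Following Cornulier and Le Boudec \cite{CLB}, the group $G$ is \textbf{densely related} if $\RR(G)\sim\N$.

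Every subset of $\N$ is equivalent to the relation range of some group, and even of a solvable group \cite[Prop.\ 1.7]{CLB}. The invariant also separates continuously many groups of type FP \cite{KLS}. In the opposite direction, a metabelian or nilpotent-by-cyclic finitely generated group is either finitely presented or densely related \cite[Th.\ 1.8]{CLB}. The general problem put forward in \cite{CLB} is to describe the relation ranges that occur in a given class of groups. In particular, it is asked there whether the above dichotomy holds for linear groups \cite[Question 1.12]{CLB}, and Bartholdi conjectured that it holds for automaton groups \cite[\S 4.3.1]{CLB}.

Our first result solves the general problem for both classes. A subset of $\N$ is \textbf{co-r.e.}\ if its complement is recursively enumerable.

\begin{thm}\label{thm-main}
There is an integer $d$ such that for every $I\subset\N$, the following are equivalent:
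\begin{enumerate}[label=\textup{(\alph*)}]
\item $I$ is equivalent to a co-r.e.\ set;
\item $I\sim\RR(G)$ for a finitely generated group $G$ with solvable word problem;
\item $I\sim\RR(G)$ for a finitely generated subgroup $G$ of $\SL_d(\Z)$;
\item $I\sim\RR(G)$ for a finitely generated subgroup $G$ of a right-angled Artin group;
\item $I\sim\RR(G)$ for a finitely generated subgroup $G$ of a direct product of two hyperbolic groups;
\item $I\sim\RR(G)$ for a group $G$ generated by a finite state automaton.
\end{enumerate}
\end{thm}

Finitely generated linear groups have solvable word problem \cite{Rab}, and finitely generated right-angled Artin groups are linear in every characteristic \cite[Th.\ A]{BN}. So condition (a) also characterizes the relation ranges of finitely generated linear groups in any prescribed characteristic. In other words, linearity restricts the relation range only through the solvability of the word problem. Taking $I=\{n!:n\in\N\}$ gives a negative answer to the question of Cornulier and Le Boudec, and a counterexample to Bartholdi's conjecture.

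It is classical that one cannot decide whether finitely many integer matrices generate a finitely presented group, because of the fibre products studied in \cite{Gru}. Our construction is effective, and gives the exact complexity of this problem.

\begin{cor}\label{cor-sigma3}
With $d$ as above, the set of finite tuples in $\SL_d(\Z)$ that generate a finitely presented group is $\Sigma^0_3$-complete.
\end{cor}

\medskip

One motivation for the question on linear groups came from asymptotic cones. A finitely generated group is \textbf{lacunary hyperbolic} if one of its asymptotic cones is a real tree. The first non-hyperbolic examples were infinitely presented small cancellation groups with sparse relators \cite{TV}. Olshanskii, Osin and Sapir \cite{OOS} asked whether a linear lacunary hyperbolic group must be hyperbolic, and this would have followed from the dichotomy \cite[Rem.\ 3.20]{CLB}. Theorem \ref{thm-main} does not settle their question. A second construction does, and shows that counterexamples exist even inside hyperbolic groups.

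\begin{thm}\label{thm-hyp}
For every $0<\varepsilon\le 1/7$ there are a group $\Gamma$, given by an explicit $C'(\varepsilon)$ presentation with seven generators and seven relators, and a $6$-generated subgroup $G\le\Gamma$, such that:
\begin{enumerate}[label=\textup{(\alph*)}]
\item $G$ has an infinite $C'(\varepsilon)$ presentation;
\item $\RR(G)\sim\{\lambda^{2^j}:j\in\N\}$ for some integer $\lambda\ge2$;
\item $G$ is lacunary hyperbolic, but is not hyperbolic.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor-OOS}
Non-hyperbolic lacunary hyperbolic groups occur among the subgroups of hyperbolic groups, of right-angled Artin groups, and of the groups $\SL_n(\Z)$. They can be chosen linear in every characteristic.
\end{cor}

The closest earlier examples that we know are the non-co-Hopfian subgroups of hyperbolic groups of Kapovich--Wise \cite{KW} and Ollivier--Wise \cite[\S 5]{OW}. There a stable letter induces an endomorphism of the subgroup, which therefore satisfies all iterates of a relator. In our example the relator involves an extra letter, and only a sparse set of conjugates of this letter is visible from the subgroup.

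\medskip

A third question of \cite[\S 4.3.1]{CLB} is whether the dichotomy holds for groups with a finite endomorphic presentation in the sense of \cite{Bar}. We answer it as well (see \S\ref{subsec-endo} for the terminology).

\begin{prop}\label{prop-endo}
Every co-r.e.\ set is equivalent to the relation range of a linear group with a finite endomorphic presentation. However, a group with an invariant finite endomorphic presentation is either finitely presented or densely related.
\end{prop}

\medskip

The proof of Theorem \ref{thm-main} has three steps. We first identify the relation range of certain graph-wreath products \cite{KM} with the set of lengths of a family of double cosets. This is a metric form of the link between double cosets and finite presentability found by Cornulier \cite{Cor}. Next we prescribe these lengths in a group of piecewise isometries of $\Z^k$ studied by Bieri and Sach \cite{BS}, by letting a register machine act on $\Z^k$. The machine has to be controlled from every configuration, as in the work of Kharlampovich, Myasnikov and Sapir \cite{KMS}. Finally we pull the double cosets back to linear groups, using the Rips construction \cite{Rip} and fibre products in the manner of \cite{BBMS}.

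We have not tried to optimize $d$. We also do not obtain a full classification when the product in Theorem \ref{thm-main}(e) is replaced by one factor.

\begin{que}
Is every co-r.e.\ set equivalent to the relation range of a finitely generated subgroup of a hyperbolic group?
\end{que}

\subsection*{Outline} Section \ref{sec-prelim} gathers preliminary results. Section \ref{sec-cosets} relates the relation range to double cosets, and Section \ref{sec-machines} constructs the required double cosets. Theorem \ref{thm-main}, Corollary \ref{cor-sigma3} and Proposition \ref{prop-endo} are proved in Section \ref{sec-classes}. Section \ref{sec-hyp} depends only on Section \ref{sec-prelim}, and proves Theorem \ref{thm-hyp} and Corollary \ref{cor-OOS}.

\section{Preliminaries}\label{sec-prelim}

\subsection{Computing the relation range}

We keep the notation $N$, $N_n$ of the introduction.

\begin{lem}\label{lem-compare}
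Let $(N'_n)_{n\ge0}$ be a non-decreasing sequence of normal subgroups of $F_S$. Assume that for some integer $c\ge1$ we have $N_n\subset N'_{cn}$ and $N'_n\subset N_{cn}$ for all $n\ge1$. Then $\RR(G)\sim\{n\ge1:N'_n\ne N'_{n-1}\}$.
\end{lem}

\begin{proof}
Suppose that $n>c$ and $N'_n\neq N'_{n-1}$, and put $m=\lfloor (n-1)/c\rfloor$. Then $N_m\subset N'_{n-1}\subsetneq N'_n\subset N_{cn}$, so $\RR_S(G)$ meets $(m,cn]$. The same argument applies with the two sequences exchanged.
\end{proof}

\begin{lem}\label{lem-core}
If $G$ has solvable word problem then $\RR_S(G)$ is co-r.e., uniformly in an algorithm for the word problem.
\end{lem}

\begin{proof}
Given $n\geq 1$, we can list the finitely many relations of length at most $n$. We have $n\notin\RR_S(G)$ if and only if each relation of length $n$ is a product of conjugates of shorter ones. If this is so, an enumeration of such products will confirm it.
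\end{proof}

\begin{lem}\label{lem-affine}
If $G\le\GL_d(\Z)$ is finitely generated, then $\RR(\Z^d\rtimes G)\sim\RR(G)$.
\end{lem}

\begin{proof}
Put $G_n=F_S/N_n$, acting on $\Z^d$ through $G$. Generate $\Z^d\rtimes G_n$ by $S$ and a basis of $\Z^d$. This group is defined by a fixed finite set of relations together with the relations of $G$ of length at most $n$. Conversely, let $w$ be a relation of $\Z^d\rtimes G$ of length at most $n$. Deleting the basis letters from $w$ gives an element of $N_n$. So the image of $w$ in $\Z^d\rtimes G_n$ lies in $\Z^d$, and is therefore trivial. Now apply Lemma \ref{lem-compare} to the kernels defining the groups $\Z^d\rtimes G_n$.
\end{proof}

\subsection{Small cancellation groups}\label{subsec-sc}

A \textbf{cyclic relator} of a presentation is a cyclic permutation of a relator or of its inverse. A piece is a common prefix of two distinct cyclic relators. The presentation is $C'(\varepsilon)$ if its relators are cyclically reduced and every piece in a cyclic relator $r$ has length less than $\varepsilon|r|$. We use the following known results.

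\begin{enumerate}[label=(SC\arabic*)]
\item\label{sc-dehn} In a $C'(1/6)$ presentation, finite or not, every non-empty reduced relation contains a prefix of some cyclic relator $r$ of length greater than $|r|/2$ \cite[\S V.4]{LS}. In particular a finite $C'(1/6)$ presentation defines a hyperbolic group.
\item\label{sc-special} A group with a finite $C'(1/6)$ presentation has a finite index subgroup that embeds in a finitely generated right-angled Artin group \cite{Wis04,Ago,HW}, and hence in a finitely generated right-angled Coxeter group \cite{DJ}.
\item\label{sc-oos} A $C'(1/7)$ presentation with finitely many generators defines a lacunary hyperbolic group if the set of lengths of its relators is not equivalent to $\N$ \cite[Prop.\ 3.12]{OOS}.
\end{enumerate}

The Galois conjugation argument in the next lemma is due to Agol; see \cite{Dou}.

\begin{lem}\label{lem-unip}
A group $\Gamma$ with a finite $C'(1/6)$ presentation is isomorphic to a subgroup of some $\GL_n(\Z)$ containing no non-trivial unipotent element.
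\end{lem}

\begin{proof}
Consider a right-angled Coxeter group on $r$ generators. For $\theta\ge1$, take the symmetric $r\times r$ matrix with entries $1$ on the diagonal, $0$ for commuting pairs of distinct generators, and $-\theta$ elsewhere. The associated reflection representation is faithful \cite{Vin}. For $\theta=(3+2\sqrt2)^j$ it takes values in $\GL_r(\Z[\sqrt2])$. Its Galois conjugate preserves the form in which $\theta$ is replaced by $\theta^{-1}$, and this form is positive definite when $j$ is large. Restriction of scalars then gives an embedding in $\GL_{2r}(\Z)$ by matrices that are diagonalizable over $\mathbf{C}$.

By \ref{sc-special}, a finite index normal subgroup $\Gamma_0$ of $\Gamma$ has such a representation. The induced representation of $\Gamma$ is faithful, and elements of $\Gamma_0$ remain diagonalizable. A unipotent element of $\Gamma$ has a positive power in $\Gamma_0$, so it has finite order and is trivial.
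\end{proof}

\section{Relation range and double cosets}\label{sec-cosets}

\begin{defn}
Let $P$ be a finitely generated group with a word length $|\cdot|$, and let $P_1,P_2\le P$. The \textbf{length} of a double coset $P_1pP_2$ is the least length of one of its elements. We denote by $\DD(P;P_1,P_2)$ the set of lengths of these double cosets. Its class does not depend on the finite generating subset.
\end{defn}

\begin{lem}\label{lem-pull}
Let $\rho:P\twoheadrightarrow Q$ be a homomorphism and $K_i=\rho(P_i)$. If every double coset $P_1pP_2$ is a union of cosets of $\ker\rho$, then $\DD(P;P_1,P_2)\sim\DD(Q;K_1,K_2)$.
\end{lem}

\begin{proof}
The double cosets in $P$ are exactly the preimages of those in $Q$. If $Q$ is generated by the images of the generators of $P$, a subset of $Q$ and its preimage have the same minimal length.
\end{proof}

For a set $\Omega$, let $W(\Omega)$ be the free product of groups $\langle\sigma_\omega\rangle$ of order two, indexed by $\omega\in\Omega$. Given $P_1,P_2\le P$, put $\Omega_i=P/P_i$ and
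\[G(P;P_1,P_2)=\bigl(W(\Omega_1)\times W(\Omega_2)\bigr)\rtimes P,\]
where $P$ acts by permuting the generators.

\begin{prop}\label{prop-cosets}
If $P$ is finitely presented and $P_1,P_2$ are finitely generated, then $G=G(P;P_1,P_2)$ is finitely generated and $\RR(G)\sim\DD(P;P_1,P_2)$.
\end{prop}

\begin{proof}
Let $T$ be a finite generating subset of $P$. Let $\sigma_i$ be the generator of $W(\Omega_i)$ indexed by the coset $P_i$, and put $S=T\cup\{\sigma_1,\sigma_2\}$. The group
\[G_*=\bigl(W(\Omega_1)\ast W(\Omega_2)\bigr)\rtimes P=\bigl\langle P,\sigma_1,\sigma_2\bigm| \sigma_i^2=1,\ [\sigma_i,P_i]=1\ \ (i=1,2)\bigr\rangle\]
is finitely presented over $S$, and $G$ is its quotient by the relations
\begin{equation}\label{eq-comm}
[\sigma_1,\,p\sigma_2p^{-1}]=1,\qquad p\in P.
\end{equation}
Let $G_n$ be the quotient of $G_*$ by the relations \eqref{eq-comm} with $|p|\le n$, and let $N'_n$ be the kernel of $F_S\to G_n$. These relations have length at most $4n+4$. So there is $c$ such that $N'_n\subset N_{cn}$ for all $n\ge1$.

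We claim that $N_n\subset N'_n$. Let $w$ be a word of length at most $n$. Moving the letters from $T^{\pm1}$ to the right, we get in $G_*$
\[w=(p_1\sigma_{i_1}p_1^{-1})\cdots(p_s\sigma_{i_s}p_s^{-1})\,p,\]
where $p,p_j\in P$ and $|p_j^{-1}p_l|\le n$ for all $j,l$. In $G_n$, each factor with $i_j=1$ commutes with each factor with $i_l=2$. Hence $w=w_1w_2p$ in $G_n$, for some $w_i\in W(\Omega_i)$. If $w$ is trivial in $G$, then $w_1$, $w_2$ and $p$ are trivial in $W(\Omega_1)$, $W(\Omega_2)$ and $P$ respectively. Thus $w$ is trivial in $G_n$, as claimed.

Finally $G_n=W_n\rtimes P$, where $W_n$ is the right-angled Coxeter group of the following bipartite graph on $\Omega_1\sqcup\Omega_2$: the vertices $pP_1$ and $p'P_2$ are adjacent when $P_1p^{-1}p'P_2$ has length at most $n$. Two non-adjacent generators do not commute, as they generate an infinite dihedral retract of $W_n$. Therefore $N'_n\ne N'_{n-1}$ if and only if $n\in\DD(P;P_1,P_2)$. We conclude by Lemma \ref{lem-compare}.
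\end{proof}

\section{Prescribing the lengths of double cosets}\label{sec-machines}

Fix a standard enumeration $(E_p)_{p\in\N}$ of the recursively enumerable sets. The goal of this section is the following.

\begin{prop}\label{prop-Q}
There are a group $Q$ of type $\mathrm F_3$ and a finitely generated subgroup $K_2\le Q$ with the following property. For every $p$, there is a finitely generated subgroup $K_1\le Q$ such that
\[\DD(Q;K_1,K_2)\sim\N\smallsetminus E_p.\]
Generators of $K_1$, as words in a fixed finite generating subset of $Q$, can be computed from $p$.
\end{prop}

\subsection{Piecewise isometries of $\Z^k$}

A \textbf{box} in $\Z^k$ is a product of $k$ intervals of $\Z$, bounded or not. Finite unions of boxes are closed under Boolean operations. A map defined on such a union is a \textbf{piecewise isometry} if its domain can be partitioned into finitely many boxes, on each of which it has the form $x\mapsto Ax+b$, with $A$ a signed permutation matrix and $b\in\Z^k$. Let $\mathrm{pei}(\Z^k)$ be the group of permutations of $\Z^k$ that are piecewise isometries. (The definition in \cite{BS} uses orthants. It gives the same group, since orthants are boxes and every box is a finite disjoint union of orthants.)

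\begin{thm}[{Bieri--Sach \cite[Th.\ A and its corollary]{BS}}]\label{thm-BS}
The group $\mathrm{pei}(\Z^k)$ is of type $\mathrm F_{2^k-1}$. In particular it is of type $\mathrm F_3$ for $k\ge2$.
\end{thm}

Let $e_1,\dots,e_k$ be the standard basis of $\Z^k$, and let $\|\cdot\|$ be the $\ell^1$-norm.

\begin{lem}\label{lem-pei}
Let $k\ge2$ and $Q=\mathrm{pei}(\Z^k)$, and let $K_2$ be the stabilizer of $0$. Then $K_2$ is finitely generated. For every $K_1\le Q$ we have
\[\DD(Q;K_1,K_2)\sim\Bigl\{\min_{x\in O}\|x\|: O\text{ is an orbit of $K_1$ in }\Z^k\Bigr\}.\]
\end{lem}

\begin{proof}
The map that translates the ray $\N e_1$ by $e_1$ and fixes all other points is a bijective piecewise isometry $\Z^k\to\Z^k\smallsetminus\{0\}$. Conjugation by it gives an isomorphism $Q\simeq K_2$.

Choose a finite generating subset of $Q$ containing the translations by $e_1,\dots,e_k$. There is $c\geq 1$ such that each generator changes the norm of each point by at most $c$. So the least length of an element $q$ with $q(0)=x$ lies between $\|x\|/c$ and $\|x\|$. It remains to note that $K_1qK_2$ is the set of elements sending $0$ into the $K_1$-orbit of $q(0)$.
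\end{proof}

\subsection{Register machines}

A \textbf{machine} with $m$ registers has a halting state $0$ and other states $1,\dots,\ell$. A configuration is a point $(j;r_1,\dots,r_m)$ of $\{0,\dots,\ell\}\times\N^m$. Each state $j\ge1$ carries one instruction, of the form
\begin{quote}
if $r_i=0$, add $v'$ to the registers and go to $j'$; otherwise, add $v''$ and go to $j''$.
\end{quote}
Here $v',v''\in\Z^m$ have non-negative coordinates, except that the $i$-th coordinate of $v''$ may be $-1$. We require $j',j''\ne j$, which can always be arranged by inserting idle states. A \textbf{run} may start from any configuration.

To \emph{pour} a register into another one means to repeat, until the first register is empty, the instruction that subtracts $1$ from the first and adds $1$ to the second. We put $\nu(j;r_1,\dots,r_m)=r_1+r_2$ and $c_n=(1;n,0,\dots,0)$.

\begin{lem}\label{lem-machine}
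There is $m\geq 2$ such that from every $p$ one can compute a machine with $m$ registers with the following properties:
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\nu$ is constant along every run;
\item the run from $c_n$ halts if and only if $n\in E_p$;
\item the run from any configuration $c$ either halts or meets the run from $c_{\nu(c)}$.
\end{enumerate}
\end{lem}

\begin{proof}
There is a primitive recursive function $f(p,n,t)\in\{0,1\}$, non-decreasing in $t$, such that $n\in E_p$ if and only if $f(p,n,t)=1$ for some $t$. By \cite{MR}, it is computed by a loop program. This is a program built from the commands $X:=0$, $X:=X+1$ and $X:=Y$, by concatenation and by the construction ``repeat $X$ times''.

We translate this program into a list of instructions $\Pi$. The commands $X:=0$ and $X:=Y$ are carried out by at most three successive loops, each of which decreases one register until it is empty. For ``repeat $X$ times'', we copy $X$ into a new register that the body of the loop does not modify. As long as this register is non-zero, we decrease it and execute the body. By induction on the structure of the program, $\Pi$ reaches its end when started \emph{from any of its states and with any register contents}. When started at its first state, with its three input registers loaded and its other registers empty, it computes $f$.

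The machine has four registers $r_1,\dots,r_4$, together with the registers of $\Pi$, which we call work registers. It repeats the following cycle, whose first instruction is that of state $1$.
\begin{enumerate}
\item Add $p$ to the first input register of $\Pi$. Pour $r_1$ into $r_2$, adding $1$ to the second input register at each step. Pour $r_3$ into $r_4$, adding $1$ to the third input register at each step.
\item Run $\Pi$. If the output register is non-zero, halt.
\item Empty the work registers. Pour $r_2$ into $r_1$ and $r_4$ into $r_3$. Add $1$ to $r_3$ and go to state $1$.
\end{enumerate}
Property (i) is clear. Put $c_{n,t}=(1;n,0,t,0,\dots,0)$. Starting from $c_{n,t}$, the machine halts during the first cycle if $f(p,n,t)=1$, and otherwise reaches $c_{n,t+1}$. This gives (ii).

Each of the three stages terminates, wherever it is entered and whatever the registers contain. So a non-halting run from $c$ eventually executes the whole of stage (3). It then reaches some $c_{n,t}$, and $n=\nu(c)$ by (i). As the run does not halt, $f(p,n,t')=0$ for all $t'\ge t$, and hence for all $t'$ by monotonicity. Therefore $c_{n,t}$ lies on the run from $c_n$, which proves (iii).
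\end{proof}

\subsection{Proof of Proposition \ref{prop-Q}}

Take $k=m+1$, with $m$ as in Lemma \ref{lem-machine}, and let $Q$ and $K_2$ be as in Lemma \ref{lem-pei}. They do not depend on $p$. Given $p$, consider the corresponding machine, and put
\[C=\{1,\dots,\ell\}\times\N^m\subset\Z^k,\qquad U=\Z^k\smallsetminus C.\]
The set $U$ contains $0$ and all configurations in the halting state.

The two branches of the instructions partition $C$ into $2\ell$ boxes. On each such box $B$, one step of the machine is the translation by a vector $v_B$. Since the state changes, $B$ and $B+v_B$ are disjoint. Let $\tau_B\in Q$ be the involution that exchanges $x$ and $x+v_B$ for all $x\in B$, and fixes all other points.

Let $h:\Z^k\to U$ translate $\{1,2,\dots\}\times\N^m$ by $\ell e_1$ and fix all other points. It is a bijective piecewise isometry. Conjugate the translations of $\Z^k$ by $h$, and extend them by the identity on $C$. This gives a subgroup of $Q$, isomorphic to $\Z^k$, that fixes $C$ pointwise and is transitive on $U$. Let $K_1$ be generated by this subgroup and the involutions $\tau_B$.

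The orbits of $K_1$ are the classes of the smallest equivalence relation in which all points of $U$ are equivalent and each point of $C$ is equivalent to its successor. The run from a point of $C$ halts if and only if the run from its successor does. So one orbit consists of $U$ and of all configurations whose run halts. By Lemma \ref{lem-machine}, the other orbits are the sets
\[O_n=\{c\in C:\nu(c)=n\text{ and the run from $c$ does not halt}\},\qquad n\notin E_p.\]
Every point of $O_n$ has norm at least $n+1$, with equality for $c_n$. The set of minimal norms of orbits is thus $\{0\}\cup\{n+1:n\notin E_p\}$, and Lemma \ref{lem-pei} gives the required equivalence.

The generators of $K_1$ are explicit piecewise isometries, and equality of such maps is decidable. An exhaustive search therefore expresses them as words in the generators of $Q$.\qed

\section{Specific classes of groups}\label{sec-classes}

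Throughout this section, $Q$, $K_1$ and $K_2$ are as in Proposition \ref{prop-Q}.

We recall the Rips construction \cite{Rip}. Given a finite presentation $\langle X\mid R\rangle$ of $Q$ with non-empty reduced relators, it produces a $C'(1/6)$ presentation
\begin{equation}\label{eq-rips}
\begin{split}
\Gamma=\bigl\langle X,a,b\bigm|{}& r=w_r\ \ (r\in R),\\
& x^{\eta}yx^{-\eta}=w_{x,\eta,y}\ \ (x\in X,\ \eta=\pm1,\ y\in\{a,b\})\bigr\rangle,
\end{split}
\end{equation}
where the right-hand sides are positive words in $a,b$ that can be taken arbitrarily long. The subgroup $M=\langle a,b\rangle$ is the kernel of the natural map $\pi:\Gamma\twoheadrightarrow Q$.

\subsection{Subgroups of products of hyperbolic groups}

We need the 1-2-3 theorem \cite{BBMS}: if $\pi:\Gamma\twoheadrightarrow Q$ has finitely generated kernel, $\Gamma$ is finitely presented and $Q$ is of type $\mathrm F_3$, then the fibre product $\{(g,h)\in\Gamma\times\Gamma:\pi(g)=\pi(h)\}$ is finitely presented.

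\begin{prop}\label{prop-product}
There are groups $B_1,B_2$, each having a subgroup of index two with a finite $C'(1/6)$ presentation, and a finitely generated subgroup $G\le B_1\times B_2$ such that $\RR(G)\sim\DD(Q;K_1,K_2)$.
\end{prop}

\begin{proof}
Choose the presentation of $Q$ so that $X$ contains subsets $X_1,X_2$ generating $K_1,K_2$. In \eqref{eq-rips}, take the right-hand sides so long that any subword of a cyclic relator $r$ involving only letters of $X^{\pm1}$ has length less than $|r|/6$. Let $L_i=\langle X_i\rangle\le\Gamma$ and
\[B_i=W(\Gamma/L_i)\rtimes\Gamma=\bigl\langle\Gamma,\sigma\bigm|\sigma^2=1,\ [\sigma,x]=1\ \ (x\in X_i)\bigr\rangle.\]
The subgroup of index two generated by $\Gamma$ and $\sigma\Gamma\sigma$ is the double $\Gamma\ast_{L_i}\Gamma$. It is presented by two copies of \eqref{eq-rips}, in which the two copies of each letter of $X_i$ are identified. A piece common to relators from different copies involves only letters of $X_i^{\pm1}$. So this presentation is $C'(1/6)$.

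Let $P\le\Gamma\times\Gamma$ be the fibre product, which is finitely presented. It acts transitively on $\Gamma/L_i$ through its $i$-th coordinate. The stabilizers of the base points are
\[P_1=\bigl\langle 1\times M,\ (x,x):x\in X_1\bigr\rangle,\qquad P_2=\bigl\langle M\times 1,\ (x,x):x\in X_2\bigr\rangle,\]
and they are finitely generated. The preimage of $P$ under $B_1\times B_2\to\Gamma\times\Gamma$ is $G=G(P;P_1,P_2)$.

The homomorphism $\rho:P\to Q$, $(g,h)\mapsto\pi(g)$, is onto and maps $P_i$ onto $K_i$. Its kernel is the product of $1\times M\le P_1$ and $M\times1\le P_2$, which are both normal in $P$. So each double coset $P_1qP_2$ is a union of cosets of $\ker\rho$. We conclude by Lemma \ref{lem-pull} and Proposition \ref{prop-cosets}.
\end{proof}

\subsection{Linear groups of fixed dimension}

The groups $B_1,B_2$ above depend on $K_1$. To obtain a dimension independent of $K_1$ we use a different ambient group. The group $H$ in the next lemma contains the double of $\Gamma\times\Gamma$ along the diagonal as a subgroup of index two. For other results on the linearity of doubles, and on the role of unipotent elements, see Douba and Tsouvalas \cite{DT}.

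\begin{lem}\label{lem-linear}
Let $\Gamma\le\GL_n(\Z)$ be an infinite subgroup without non-trivial unipotent elements. Let $\Gamma\times\Gamma$ act on the set $\Gamma$ by $(g_1,g_2)\cdot g=g_1gg_2^{-1}$. Then $H=W(\Gamma)\rtimes(\Gamma\times\Gamma)$ embeds in $\GL_{n'}(\Z)$ for some $n'$.
\end{lem}

\begin{proof}
For $g\in\Gamma$, let $\psi(g)$ be the sum of the squares of the coefficients of the polynomial $\det(Y-g)-(Y-1)^n\in\Z[Y]$. The function $\psi$ is invariant under conjugation, and vanishes only at $g=1$. Define a symmetric bilinear form on the free abelian group $\Z[\Gamma]$ by
\[\beta(g,h)=1-\psi(g^{-1}h)-\psi(h^{-1}g).\]
It is invariant under $\Gamma\times\Gamma$. We have $\beta(g,g)=1$, and $\beta(g,h)\le-1$ for $g\ne h$.

Since $\beta(g,h)$ is an integral polynomial in the entries of $g^{\pm1}$ and $h^{\pm1}$, it can be written $\sum_{j=1}^r\alpha_j(g)\alpha'_j(h)$ for some functions $\alpha_j,\alpha'_j:\Gamma\to\Z$. The kernel of the additive map $(\alpha_1,\dots,\alpha_r):\Z[\Gamma]\to\Z^r$ is contained in the radical of $\beta$. Hence the quotient $\Lambda$ of $\Z[\Gamma]$ by this radical is finitely generated. It is also torsion-free, so it is free abelian of finite rank.

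Let $\sigma_g$ act on $\Z[\Gamma]$ by the reflection $\xi\mapsto\xi-2\beta(\xi,g)g$. Together with the action of $\Gamma\times\Gamma$, this defines an action of $H$ that preserves $\beta$, and so descends to $\Lambda$. We show that $W(\Gamma)$ acts faithfully on $\Lambda$.

Let $w=\sigma_{g_l}\cdots\sigma_{g_1}$, with $l\ge1$ and $g_j\ne g_{j+1}$. Choose $h\in\Gamma$ different from all $g_j$. Put $\xi_0=h$ and $\xi_j=\sigma_{g_j}\xi_{j-1}$, and define $f_j(g)=\beta(\xi_j,g)$ for $g\in\Gamma\smallsetminus\{h\}$. We claim that
\begin{equation}\label{eq-pingpong}
f_j(g)+f_j(g')<0\ \text{ whenever } g\ne g',\qquad\text{and}\qquad f_j(g_{j+1})<0\ \text{ if } j<l.
\end{equation}
For $j=0$ this holds because $f_0$ is negative. Assume that it holds for $j-1$. Then $f_j(g_j)=-f_{j-1}(g_j)>0$, while for $g\ne g_j$
\[f_j(g)=f_{j-1}(g)-2f_{j-1}(g_j)\beta(g_j,g)\le f_{j-1}(g)+2f_{j-1}(g_j).\]
So $f_j(g)+f_j(g_j)\le f_{j-1}(g)+f_{j-1}(g_j)<0$. In particular $f_j(g)<0$ for all $g\ne g_j$, and \eqref{eq-pingpong} follows for $j$.

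Thus $\xi_l=h+\sum_j\mu_jg_j$ with $\mu_j=-2f_{j-1}(g_j)>0$. This gives $\beta(\xi_l,h)<1=\beta(h,h)$, so $w$ moves the image of $h$ in $\Lambda$. It follows that the homomorphism $H\to\GL(\Lambda)\times\Gamma\times\Gamma$ is injective.
\end{proof}

\begin{prop}\label{prop-fixed}
There is $d$ such that from every $p$ one can compute a finite tuple in $\SL_d(\Z)$ generating a group $G_p$ with $\RR(G_p)\sim\N\smallsetminus E_p$. The group $G_p$ has the form considered in Proposition \ref{prop-cosets}.
\end{prop}

\begin{proof}
Fix one Rips extension $\pi:\Gamma\twoheadrightarrow Q$, independently of $p$. By Lemmas \ref{lem-unip} and \ref{lem-linear}, the group $H=W(\Gamma)\rtimes(\Gamma\times\Gamma)$ is linear over $\Z$. So we can fix an embedding of $H\times H\times\SL_2(\Z)\times\SL_2(\Z)$ in some $\SL_d(\Z)$.

Given $p$, the groups $\pi^{-1}(K_i)$ are finitely generated. Choose free groups $\Phi_i\le\SL_2(\Z)$ of finite rank and epimorphisms $\kappa_i:\Phi_i\to\pi^{-1}(K_i)$. The group $P=\Gamma\times\Phi_1\times\Phi_2$ is finitely presented. For $i=1,2$ it acts transitively on a copy $\Omega_i$ of $\Gamma$, by
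\[(g,\phi_1,\phi_2)\cdot\omega=g\,\omega\,\kappa_i(\phi_i)^{-1}.\]
The stabilizer of $1$ is $P_i=\{(\kappa_i(\phi_i),\phi_1,\phi_2)\}\simeq\Phi_1\times\Phi_2$, which is finitely generated. The group $G_p=G(P;P_1,P_2)$ embeds in $H\times H\times\Phi_1\times\Phi_2$ through
\[(w_1,w_2;g,\phi_1,\phi_2)\longmapsto\bigl((w_1;g,\kappa_1(\phi_1)),\ (w_2;g,\kappa_2(\phi_2)),\ \phi_1,\ \phi_2\bigr).\]
Since $H$ is finitely generated and the embedding in $\SL_d(\Z)$ is fixed, matrices generating $G_p$ are computable from $p$.

We have $\Phi_2\le P_1$ and $\Phi_1\le P_2$, and these subgroups are normal in $P$. The image of $P_i$ in $P/(\Phi_1\times\Phi_2)=\Gamma$ is $\pi^{-1}(K_i)$, which contains $M$. So Lemma \ref{lem-pull} applies to $\rho(g,\phi_1,\phi_2)=\pi(g)$. With Propositions \ref{prop-cosets} and \ref{prop-Q}, it gives $\RR(G_p)\sim\N\smallsetminus E_p$.
\end{proof}

\subsection{The classification}

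\begin{proof}[Proof of Theorem \ref{thm-main}]
The groups in (c)--(f) have solvable word problem, so each of these conditions implies (b). Lemma \ref{lem-core} shows that (b) implies (a).

Assume (a), say $I\sim\N\smallsetminus E_p$. Proposition \ref{prop-fixed} gives (c). The groups $B_1,B_2$ of Proposition \ref{prop-product} are hyperbolic, which gives (e). By \ref{sc-special}, the subgroup $G\le B_1\times B_2$ has a finite index subgroup that embeds in a product of two right-angled Artin groups, which is again a right-angled Artin group. Passing to a finite index subgroup does not change the relation range, so (d) holds.

Finally, \v{S}uni\'c and Ventura \cite{SV}, building on work of Brunner and Sidki, proved that $\Z^d\rtimes G$ is generated by a finite state automaton for every finitely generated $G\le\GL_d(\Z)$. So (f) follows from (c) and Lemma \ref{lem-affine}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-sigma3}]
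A tuple $S$ generates a finitely presented group $G$ if and only if there is $n_0$ such that $n\notin\RR_S(G)$ for all $n\ge n_0$. By Lemma \ref{lem-core} this is a $\Sigma^0_3$ condition. Conversely, $G_p$ is finitely presented if and only if $E_p$ is cofinite, and the set of such $p$ is $\Sigma^0_3$-complete \cite[\S IV.3]{Soa}.
\end{proof}

\subsection{Endomorphic presentations}\label{subsec-endo}

A \textbf{finite endomorphic presentation} of $G$ consists of a finite generating subset $S$, finite subsets $R_0,R_1\subset F_S$, and a finite set $\Psi$ of endomorphisms of $F_S$. One requires that $N$ be the normal closure of $R_0$ and of the images of $R_1$ under the monoid generated by $\Psi$. The presentation is \textbf{invariant} if $\varphi(N)\subset N$ for all $\varphi\in\Psi$. This is automatic when $R_0$ is empty.

\begin{proof}[Proof of Proposition \ref{prop-endo}]
We use the notation of the proof of Proposition \ref{prop-cosets}. Let $R_0$ be a finite set of defining relators of $G_*$, and let $R_1=\{[\sigma_1,\sigma_2]\}$. For $t\in T^{\pm1}$, let $\varphi_t$ send $\sigma_2$ to $t\sigma_2t^{-1}$ and fix the other generators. The images of $R_1$ under the monoid generated by the $\varphi_t$ are the relations \eqref{eq-comm}. So the groups $G_p$ have finite endomorphic presentations, and the first statement follows from Proposition \ref{prop-fixed}.

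Now consider an invariant presentation. Choose an integer $c\ge2$ such that $|\varphi(s)|\le c$ for all $\varphi\in\Psi$ and $s\in S$. Invariance gives $\varphi(N_n)\subset N_{cn}$ for all $n$. If $G$ is not densely related, then $N_n=N_{cn}$ for arbitrarily large $n$. Take such an $n$ with $R_0\cup R_1\subset N_n$. Then $N_n$ is stable under $\Psi$, so $N_n=N$ and $G$ is finitely presented.
\end{proof}

\section{Lacunary hyperbolic subgroups of hyperbolic groups}\label{sec-hyp}

\subsection{The hyperbolic group}

Fix $0<\varepsilon\le1/7$ and an integer $k\ge30/\varepsilon$. For letters $a,b$ and $1\le j\le4$, put
\[w_j(a,b)=ab^{jk+1}\,ab^{jk+2}\cdots ab^{jk+k}.\]
Let $\lambda$ be the length of $w_4$. Define $\Gamma$ by the generators $e,t,x,y,z,u,v$ and the relations
\begin{align*}
&\text{(R1)}\quad exe^{-1}=w_1(x,y), &&\text{(R2)}\quad eye^{-1}=w_2(x,y),\\
&\text{(R3)}\quad eue^{-1}=w_4(u,v), &&\text{(R4)}\quad eve^{-1}=w_4(v,u),\\
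&\text{(R5)}\quad ete^{-2}t^{-1}=w_3(x,y), &&\text{(R6)}\quad tzt^{-1}=w_1(z,x),\\
&\text{(R7)}\quad 1=\prod_{l=1}^k z\,u^l\,v^{k+1-l}.
\end{align*}
The subgroup of Theorem \ref{thm-hyp} is
\[G=\langle x,\,y,\,z,\,u,\,v,\,te^{-1}\rangle\le\Gamma.\]

In each relation, the left-hand side has length at most $5$, and the right-hand side is a positive word in $x,y,z,u,v$ of length at least $k^2$. Call \textbf{signature} a subword $ab^na$ of one of the first six right-hand sides $w_j(a,b)$, or a cyclic subword $zu^lv^{k+1-l}z$ of the last one, or the inverse of such a word.

\begin{lem}\label{lem-signature}
Every subword of length at least $30k$ of a cyclic relator contains a signature. The presentation of $\Gamma$ is $C'(\varepsilon)$.
\end{lem}

\begin{proof}
Deleting the letters of the left-hand side from such a subword leaves at most two segments, one of which has length at least $12k$. The letter $a$ occurs in every subword of $w_j(a,b)$ of length $5k+1$, and the same holds for the letter $z$ in the cyclic word (R7). So the long segment contains two consecutive occurrences of that letter or of its inverse, and hence a signature.

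The letters and exponents in a signature determine the relator, its orientation and the position in it. So a piece contains no signature, and has length less than $30k\le\varepsilon k^2$.
\end{proof}

\subsection{A complex for the subgroup}

Let $J=\{1,2,4,8,\dots\}$. We define a $2$-complex $Y$ with oriented labelled edges, whose vertices are the integers $i\ge1$. At each vertex $i$ there are:
\begin{itemize}
\item an edge from $i$ to $i+1$ labelled $e$, and an edge from $i$ to $2i$ labelled $t$;
\item four loops labelled $x,y,u,v$;
\item a loop labelled $z$, if $i\in J$.
\end{itemize}
Each vertex has at most one outgoing edge and at most one incoming edge with a given label. Hence \emph{two paths with the same label that agree on one edge, at the same position, agree everywhere}.

Both sides of (R1)--(R5) can be read from any vertex $i$, and give closed paths. For instance the left-hand side of (R5) visits $i$, $i+1$, $2i+2$, $2i+1$, $2i$, $i$. The same is true of (R6) and (R7) when $i\in J$. In each of these cases we attach a $2$-cell along the corresponding relator, and we say that it is based at $i$. Note that all letters of the right-hand side are read along loops at $i$.

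Reading labels defines a homomorphism $\pi_1(Y,1)\to\Gamma$. The next lemma is an instance of the principle that immersions without missing shells are $\pi_1$-injective (see \cite{Wis12}). We give a direct proof.

\begin{lem}\label{lem-inj}
The homomorphism $\pi_1(Y,1)\to\Gamma$ is injective.
\end{lem}

\begin{proof}
Let $\gamma$ be a non-empty closed edge path at $1$ whose label is trivial in $\Gamma$. It is enough to show that $\gamma$ is homotopic to a shorter path. If its label is not reduced, then $\gamma$ backtracks and we are done. Otherwise, by \ref{sc-dehn}, it has a subpath $\gamma_0$ labelled $s$, where $ss'$ is a cyclic relator and $|s|>|s'|$.

Since $|s|>k^2/2\ge30k$, the word $s$ contains a signature. Pick a letter of this signature, choosing it to be $z^{\pm1}$ if the relator is (R6) or (R7). The corresponding edge of $\gamma_0$ is a loop at some vertex $i$, and $i\in J$ in the cases (R6) and (R7). So $Y$ has a $2$-cell for this relator based at $i$. The chosen letter belongs to the right-hand side, so the boundary of this cell reads it along the same loop. Therefore $\gamma_0$ coincides with the arc of the boundary labelled $s$. Pushing $\gamma_0$ across the cell shortens $\gamma$.
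\end{proof}

\subsection{The presentation of the subgroup}

The edges labelled $e$ form a spanning tree of $Y$. So $\pi_1(Y,1)$ is generated by the other edges, which we denote by $x_i,y_i,u_i,v_i,t_i$ for $i\ge1$ and $z_i$ for $i\in J$, according to their label and initial vertex. The defining relations are
\begin{equation}\label{eq-rec}
\begin{aligned}
x_{i+1}&=w_1(x_i,y_i), & y_{i+1}&=w_2(x_i,y_i),\\
u_{i+1}&=w_4(u_i,v_i), & v_{i+1}&=w_4(v_i,u_i),\\
t_{i+1}&=w_3(x_i,y_i)\,t_i, & z_{2i}&=t_i^{-1}\,w_1(z_i,x_i)\,t_i\quad(i\in J),
\end{aligned}
\end{equation}
together with $r_i=1$ for $i\in J$, where
\[r_i=\prod_{l=1}^k z_i\,u_i^{\,l}\,v_i^{\,k+1-l}.\]
Each generator of index greater than $1$ is the left-hand side of exactly one relation in \eqref{eq-rec}, and the right-hand side of that relation involves only smaller indices. We can therefore eliminate all these generators and relations. The remaining generators $x_1,y_1,z_1,u_1,v_1,t_1$ map to $x,y,z,u,v,te^{-1}$ in $\Gamma$. By Lemma \ref{lem-inj},
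\begin{equation}\label{eq-pres}
G\simeq\bigl\langle x_1,y_1,z_1,u_1,v_1,t_1\bigm| r_i\ \ (i\in J)\bigr\rangle,
\end{equation}
where $z_i,u_i,v_i$ now stand for the reduced words defined by \eqref{eq-rec}.

\begin{lem}\label{lem-G}
The presentation \eqref{eq-pres} is $C'(2/k)$, and
\[k(k+1)\lambda^{i-1}\le|r_i|\le k(k+2)\lambda^{i-1}.\]
\end{lem}

\begin{proof}
All right-hand sides in \eqref{eq-rec} have length at most $\lambda$. By induction, $z_i$ is a word in $x_1,y_1,z_1,t_1$ of length at most $\lambda^{i-1}$. It is non-empty, because its exponent sum in $z_1$ is $k^j$ for $i=2^j$. The words $u_i$ and $v_i$ are positive words in $u_1,v_1$ of length exactly $\lambda^{i-1}$. They are different, as they begin with $u_1$ and $v_1$ respectively.

So $r_i$ is cyclically reduced as written, and the bounds on its length follow. Its maximal cyclic subwords in the letters $u_1,v_1$ are the words $u_i^{\,l}v_i^{\,k+1-l}$, which we call blocks. Blocks with different indices $(i,l)$ are different words. Hence a subword of a cyclic relator that contains a block, or its inverse, together with both neighbouring letters determines the relator, its orientation and the position in it. Such a subword is not a piece.

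The blocks of $r_i$ start at intervals of $|r_i|/k$, and a block with its two neighbouring letters has length at most $|r_i|/k+1$. So every cyclic subword of $r_i$ of length at least $2|r_i|/k$ contains a block with both its neighbours. It follows that pieces in $r_i^{\pm 1}$ have length less than $2|r_i|/k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-hyp}]
The presentation of $\Gamma$ is $C'(\varepsilon)$ by Lemma \ref{lem-signature}. Since $2/k\le\varepsilon$, Lemma \ref{lem-G} gives (a).

Let $N'_n$ be the normal closure of the relators $r_i$ of length at most $n$. Clearly $N'_n\subset N_n$, and repeated use of \ref{sc-dehn} gives $N_n\subset N'_{2n}$. No $r_i$ contains more than half of a cyclic permutation of another relator or of its inverse. So by \ref{sc-dehn}, no $r_i$ follows from the other relators. Lemmas \ref{lem-compare} and \ref{lem-G} then give
\[\RR(G)\sim\{|r_i|:i\in J\}\sim\{\lambda^{2^j}:j\in\N\},\]
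which is (b). This set is infinite, so $G$ is not finitely presented, and in particular is not hyperbolic. It is not equivalent to $\N$, so $G$ is lacunary hyperbolic by \ref{sc-oos}. This proves (c).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-OOS}]
The group $\Gamma$ is hyperbolic, and it is linear over $\Z$ by Lemma \ref{lem-unip}. By \ref{sc-special}, a finite index subgroup $G_0$ of $G$ embeds in a finitely generated right-angled Artin group, so $G_0$ is linear in every characteristic \cite[Th.\ A]{BN}. Being quasi-isometric to $G$, the group $G_0$ is lacunary hyperbolic and not hyperbolic.
\end{proof}

\begin{thebibliography}{BBMS00}

\bibitem[Ago13]{Ago} I.~Agol, \emph{The virtual Haken conjecture}, with an appendix by I.~Agol, D.~Groves and J.~Manning, Doc. Math. \textbf{18} (2013), 1045--1087.

\bibitem[Bar03]{Bar} L.~Bartholdi, \emph{Endomorphic presentations of branch groups}, J. Algebra \textbf{268} (2003), 419--443.

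\bibitem[BBMS00]{BBMS} G.~Baumslag, M.~R. Bridson, C.~F. Miller III and H.~Short, \emph{Fibre products, non-positive curvature, and decision problems}, Comment. Math. Helv. \textbf{75} (2000), 457--477.

\bibitem[BN19]{BN} F.~Berlai and J.~de la Nuez Gonz\'alez, \emph{Linearity of graph products}, arXiv:1906.11958.

\bibitem[BS16]{BS} R.~Bieri and H.~Sach, \emph{Groups of piecewise isometric permutations of lattice points}, arXiv:1606.07728.

\bibitem[Bow98]{Bow} B.~H. Bowditch, \emph{Continuously many quasi-isometry classes of $2$-generator groups}, Comment. Math. Helv. \textbf{73} (1998), 232--236.

\bibitem[Cor06]{Cor} Y.~Cornulier, \emph{Finitely presented wreath products and double coset decompositions}, Geom. Dedicata \textbf{122} (2006), 89--108.

\bibitem[CLB17]{CLB} Y.~Cornulier and A.~Le Boudec, \emph{Densely related groups}, arXiv:1610.09469, version of August 2017.

\bibitem[DJ00]{DJ} M.~W. Davis and T.~Januszkiewicz, \emph{Right-angled Artin groups are commensurable with right-angled Coxeter groups}, J. Pure Appl. Algebra \textbf{153} (2000), 229--235.

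\bibitem[Dou]{Dou} S.~Douba, \emph{Thin right-angled Coxeter groups in some uniform arithmetic lattices}, note available on the author's web page.

\bibitem[DT26]{DT} S.~Douba and K.~Tsouvalas, \emph{Matrix entries, unipotents, and linearity of amalgams}, arXiv:2603.23969.

\bibitem[Gru78]{Gru} F.~J. Grunewald, \emph{On some groups which cannot be finitely presented}, J. London Math. Soc. (2) \textbf{17} (1978), 427--436.

\bibitem[HW08]{HW} F.~Haglund and D.~T. Wise, \emph{Special cube complexes}, Geom. Funct. Anal. \textbf{17} (2008), 1551--1620.

\bibitem[KW01]{KW} I.~Kapovich and D.~T. Wise, \emph{On the failure of the co-Hopf property for subgroups of word-hyperbolic groups}, Israel J. Math. \textbf{122} (2001), 125--147.

\bibitem[KMS17]{KMS} O.~Kharlampovich, A.~Myasnikov and M.~Sapir, \emph{Algorithmically complex residually finite groups}, Bull. Math. Sci. \textbf{7} (2017), 309--352.

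\bibitem[KM16]{KM} P.~H. Kropholler and A.~Martino, \emph{Graph-wreath products and finiteness conditions}, J. Pure Appl. Algebra \textbf{220} (2016), 422--434.

\bibitem[KLS20]{KLS} R.~P. Kropholler, I.~J. Leary and I.~Soroko, \emph{Uncountably many quasi-isometry classes of groups of type FP}, Amer. J. Math. \textbf{142} (2020), 1931--1944.

\bibitem[LS77]{LS} R.~C. Lyndon and P.~E. Schupp, \emph{Combinatorial group theory}, Springer, 1977.

\bibitem[MR67]{MR} A.~R. Meyer and D.~M. Ritchie, \emph{The complexity of loop programs}, Proc. 22nd ACM National Conference (1967), 465--469.

\bibitem[OW07]{OW} Y.~Ollivier and D.~T. Wise, \emph{Kazhdan groups with infinite outer automorphism group}, Trans. Amer. Math. Soc. \textbf{359} (2007), 1959--1976.

\bibitem[OOS09]{OOS} A.~Yu. Olshanskii, D.~V. Osin and M.~V. Sapir, \emph{Lacunary hyperbolic groups}, with an appendix by M.~Kapovich and B.~Kleiner, Geom. Topol. \textbf{13} (2009), 2051--2140.

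\bibitem[Rab60]{Rab} M.~O. Rabin, \emph{Computable algebra, general theory and theory of computable fields}, Trans. Amer. Math. Soc. \textbf{95} (1960), 341--360.

\bibitem[Rip82]{Rip} E.~Rips, \emph{Subgroups of small cancellation groups}, Bull. London Math. Soc. \textbf{14} (1982), 45--47.

\bibitem[Soa87]{Soa} R.~I. Soare, \emph{Recursively enumerable sets and degrees}, Springer, 1987.

\bibitem[\v SV12]{SV} Z.~\v{S}uni\'c and E.~Ventura, \emph{The conjugacy problem in automaton groups is not solvable}, J. Algebra \textbf{364} (2012), 148--154.

\bibitem[TV00]{TV} S.~Thomas and B.~Velickovic, \emph{Asymptotic cones of finitely generated groups}, Bull. London Math. Soc. \textbf{32} (2000), 203--208.

\bibitem[Vin71]{Vin} \`E.~B. Vinberg, \emph{Discrete linear groups generated by reflections}, Math. USSR Izv. \textbf{5} (1971), 1083--1119.

\bibitem[Wis04]{Wis04} D.~T. Wise, \emph{Cubulating small cancellation groups}, Geom. Funct. Anal. \textbf{14} (2004), 150--214.

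\bibitem[Wis12]{Wis12} D.~T. Wise, \emph{From riches to raags: $3$-manifolds, right-angled Artin groups, and cubical geometry}, CBMS Regional Conference Series in Mathematics 117, Amer. Math. Soc., 2012.

\end{thebibliography}

\end{document}
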